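\documentclass[12pt,letterpaper,oneside]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\out}{\operatorname{Out}(F_n)}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bsig}{\boldsymbol{\sigma}}
\newcommand{\from}{\colon\thinspace}

\begin{document}

\title[Quasi-isometry classes of mapping tori]{Quasi-isometry classes of mapping tori of fully irreducible automorphisms}
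\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for every sufficiently large $n$, the mapping tori of the atoroidal fully irreducible elements of $\out$ fall into infinitely many quasi-isometry classes. In contrast, the mapping tori of pseudo-Anosov maps of closed surfaces form a single class. We also find a two-generator semigroup of atoroidal fully irreducible elements in which two elements have quasi-isometric mapping tori if and only if they have conjugate powers.
\end{abstract}

\maketitle

\section{Introduction}

An outer automorphism $\phi$ of the free group $F_n$ is represented by a homotopy equivalence of a graph. The mapping torus of this map has fundamental group
\[ \Gamma_\phi = F_n \rtimes_\phi \ZZ, \]
and we call this group the mapping torus of $\phi$ as well. Much of what is known about these groups was found by comparing them with surface bundles over the circle.

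By a theorem of Thurston \cite{Thu}, the mapping torus of a pseudo-Anosov map of a closed surface is a hyperbolic $3$--manifold. Its fundamental group is thus quasi-isometric to $\HH^3$, whatever the surface and whatever the map. The group $\Gamma_\phi$ is Gromov hyperbolic exactly when $\phi$ is atoroidal \cite{BF,Bri}. Algom-Kfir and Rafi \cite{AR} point out that these hyperbolic groups are not all quasi-isometric, because Bowditch's theorem \cite{Bow} detects splittings over $\ZZ$ in the boundary. Such splittings, however, come from reducible automorphisms. The counterparts of pseudo-Anosov maps of closed surfaces are the atoroidal \emph{fully irreducible} automorphisms, and for these the boundary is always the Menger curve \cite{KK}. Algom-Kfir, Hilion and Stark \cite{AHS} studied this boundary with the open problem of quasi-isometric classification in view. To our knowledge, it was not known whether these groups all lie in one class, as they do for surfaces.

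It is shown in \cite{AR} that one feature of surface bundles, the finiteness theorem of Farb, Leininger and Margalit \cite{FLM} for small dilatations, has an analogue for graphs. Our first theorem says that their large scale uniformity has none, even when the rank is fixed.

\begin{theoremA}
For every $n \geq 10^{11}$, the mapping tori of the atoroidal fully irreducible elements of $\out$ fall into infinitely many quasi-isometry classes. Moreover, there is $\kappa>0$ so that, for all large $R$, the elements with dilatation at most $R$ account for at least $R^\kappa$ classes.
\end{theoremA}

This follows from a complete classification on a semigroup. Given $\phi_0,\phi_1 \in \out$ and a nonempty word $w=w_0\cdots w_{\ell-1}$ in the letters $0,1$, write $\phi_w=\phi_{w_0}\cdots\phi_{w_{\ell-1}}$. Let $w^\infty \in \{0,1\}^\ZZ$ be the periodic sequence determined by $w$.

\begin{theoremB}
For every $n \geq 10^{11}$ there are $\phi_0,\phi_1\in\out$ so that every $\phi_w$ is atoroidal and fully irreducible, and so that the following are equivalent for any two words $w,z$.
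\begin{enumerate}
\item $\Gamma_{\phi_w}$ and $\Gamma_{\phi_z}$ are quasi-isometric.
\item $\Gamma_{\phi_w}$ and $\Gamma_{\phi_z}$ are commensurable.
\item $\phi_w$ and $\phi_z$ have conjugate positive powers.
\item $z^\infty$ is a shift of $w^\infty$.
\end{enumerate}
\end{theoremB}

The bound on $n$ comes from our construction, and we have not tried to optimize it. Small ranks remain open.

We realize the groups $\Gamma_{\phi_w}$ as cocompact lattices in Fuchsian buildings. Quasi-isometries of such buildings are rigid, by theorems of Bourdon and Pajot \cite{BP} and Xie \cite{Xie}. Kielak and Linton \cite{KL} proved a criterion under which a hyperbolic group is virtually free-by-cyclic, and it applies to some lattices in right-angled buildings. It passes to an unspecified subgroup of finite index, so it does not control the rank of the fiber. Our task is to change the building while the fiber stays the same.

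In \S\ref{Sec:Construction} we construct a finite quotient of a building, and in \S\ref{Sec:Tori} we give its infinite cyclic cover a height function without critical points. This is a form of Bestvina--Brady Morse theory \cite{BB}, with walls used as in \cite{JNW}. At each level of the cover some polygons can be reglued without disturbing the heights. In \S\ref{Sec:Irreducible} we prove full irreducibility, using Wise's idea of sectional curvature \cite{Wise} and the link between reducibility and subgroups studied by Mutanguha \cite{Mut}. In \S\ref{Sec:QI} we read the sequence of regluings from the building. That buildings with the same links can be distinguished by the way their links fit together goes back to Gaboriau and Paulin \cite{GP} and Haglund \cite{Hag}.

\section{Background}

\subsection{Automorphisms}
An element $\phi\in\out$ is \emph{atoroidal} if no positive power fixes a nontrivial conjugacy class. It is \emph{fully irreducible} if no positive power fixes the conjugacy class of a nontrivial proper free factor. Its \emph{dilatation} $\lambda_\phi$ is the largest exponential growth rate of the length of a conjugacy class under iteration. If $\phi$ has an $A$--Lipschitz representative on a rose, then $\lambda_\phi\leq A$.

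\subsection{Fuchsian buildings}
Let $\Pi$ be a compact convex hyperbolic polygon with $k\geq5$ sides, labelled cyclically by $1,\dots,k$. The vertex between sides $i$ and $i+1$ has label $i$. Assume that the angle at vertex $k$ is $\pi/3$ and that the other angles are right. Fix a prime $q$ and integers $a_1,\dots,a_k\geq3$ with $a_1=a_k=q+1$.

\begin{definition}
A \emph{$\Pi$--complex} is a connected $2$--complex glued from copies of $\Pi$, called \emph{chambers}, by label preserving isometries, with the following properties. We call the label of an edge or a vertex its \emph{type}.
\begin{enumerate}
\item Every edge of type $i$ lies in exactly $a_i$ chambers.
\item The link of a vertex of type $i<k$ is a complete bipartite graph.
\item The link of a vertex of type $k$ is the incidence graph of the projective plane $\PP^2(\FF_q)$. Edges of type $1$ are the points and edges of type $k$ are the lines.
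\end{enumerate}
An \emph{$i$--panel} is the set of chambers containing a given edge of type $i$.
\end{definition}

A $\Pi$--complex is determined by its set of chambers and the $k$ partitions of this set into panels. The link of a vertex of type $i$ is a component of the graph whose vertices are the $i$--panels and $(i+1)$--panels and whose edges are the chambers. We use the following two results.

\begin{theorem}[\cite{Tits,GP}]\label{Thm:Local}
The universal cover of a $\Pi$--complex is a thick Fuchsian building with chamber $\Pi$. In particular, it is $\mathrm{CAT}(-1)$.
\end{theorem}

\begin{theorem}[{\cite[Theorem 1.1]{Xie}}]\label{Thm:Xie}
A quasi-isometry between two thick Fuchsian buildings that admit cocompact lattices lies at finite distance from an isomorphism of $2$--complexes.
\end{theorem}

\subsection{Height functions}

\begin{definition}
A real function $h$ on the chambers of a $\Pi$--complex $X$ is a \emph{height function} if the following hold.
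\begin{enumerate}
\item Only finitely many chambers have heights in any bounded interval.
\item Every edge and every vertex lies in a unique lowest chamber and a unique highest chamber.
\item For every chamber $c$, the open cells of $\partial c$ at which $c$ is lowest form the complement of a closed arc in $\partial c$. The same holds for the cells at which $c$ is highest.
\end{enumerate}
\end{definition}

For $t$ not a value of $h$, let $G_t$ be the graph formed by the edges and vertices that lie both in a chamber below $t$ and in a chamber above $t$. For two such numbers $s<t$, let $X_{s,t}$ be the union of $G_s$ and the chambers with heights in $(s,t)$.

\begin{proposition}\label{Prop:Morse}
The complex $X_{s,t}$ deformation retracts onto $G_s$, and also onto $G_t$. Hence each inclusion $G_t\to X$ is a homotopy equivalence.
\end{proposition}

\begin{proof}
Add the chambers to $G_s$ in order of increasing height, breaking ties arbitrarily. A cell of $\partial c$ is present before $c$ is added exactly when $c$ is not lowest there. So each chamber is attached along an arc, and $X_{s,t}$ retracts onto $G_s$.

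An edge or a vertex lies in $X_{s,t}$ exactly when the interval spanned by the heights of its chambers meets $[s,t]$. Hence $X_{s,t}$ is also the union of $G_t$ and the same chambers, and we can repeat the argument from above. Finally, the complexes $X_{s,t}$ exhaust $X$.
\end{proof}

\section{A finite complex}\label{Sec:Construction}

From now on $q=101$. Then $\nu=q^2+q+1=10303$ is prime. Put
\[ a=q+1,\quad b=(q-1)^2\nu,\quad m=2(q-1)^2,\quad k=2q+1,\quad N=ma\nu=2ab. \]
Let $a_i=a$ for odd $i$, let $a_2=a_{k-1}=2b$, and let $a_i=b$ for the other even $i$. Put $r_i=N/(a_ia_{i+1})$ for $i<k$, and $r_k=m$. Thus
\[ r_1=r_2=r_{k-2}=r_{k-1}=1,\qquad r_i=2 \quad\text{for } 3\leq i\leq k-3. \]
A $\Pi$--complex with $N$ chambers has $N/a_i$ edges and $r_i$ vertices of type $i$. The numbers are chosen so that its Euler characteristic is zero:
\begin{equation}\label{Eq:Euler}
\sum_{i=1}^k \frac{N}{a_i}-\sum_{i=1}^k r_i=N.
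\end{equation}
Indeed, the $a$ odd indices contribute $N$ to the first sum. The even indices contribute $2(q^2-1)$, which is the value of the second sum.

The set $C$ of chambers will be the set of flags of $m$ disjoint copies of $\PP^2(\FF_q)$. We identify a point or a line with the set of its flags. The points will be the $1$--panels and the lines will be the $k$--panels. The indices $2,\dots,k-1$ are called \emph{inner}.

By Singer's theorem \cite{Sin}, the points and the lines of each plane can be labelled by $\ZZ/\nu$ so that $x$ lies on $y$ exactly when $y-x$ belongs to a fixed set of size $a$. The value of $y-x$ divides the flags into perfect matchings $D_1,\dots,D_a$ of the incidence graph. Since $\nu$ is prime, the union of any two is a Hamiltonian cycle.

Group the planes into pairs, each with a \emph{left} and a \emph{right} plane. Let $\iota$ be the involution of $C$ that exchanges the two planes of each pair and preserves labels. We call $c$ and $\iota c$ \emph{twins}. Delete one flag from $D_1\cup D_2$ in each left plane, and one from $D_5\cup D_6$ in each right plane. What remains is a Hamiltonian path, the \emph{low path} of the plane. One end is a point and the other is a line. Choose a \emph{root} flag in each low path, away from the ends. If $c$ lies $j$ steps from the root along a low path, put
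\[ \theta(c)=-\frac1{3+j},\qquad \theta(\iota c)=\frac1{3+j}. \]
Put $\theta=0$ on all other flags. On each point and each line, $\theta$ has a unique minimum, at the flag of the low path that is nearest to the root. The roots are the only flags that are minimal on both their point and their line. Maxima behave in the same way, since $\theta\circ\iota=-\theta$.

The aim of this section is the following proposition. The set $L_i$ will consist of the chambers that are lowest along side $i$, and $H_i$ of those that are highest.

\begin{proposition}\label{Prop:Complex}
There is a $\Pi$--complex $Y$ with chamber set $C$, and there are subsets $L_i,H_i,S$ of $C$, with the following properties.
\begin{enumerate}
\item Every $i$--panel contains exactly one chamber of $L_i$ and exactly one of $H_i$, and these are distinct. For $i=1,k$ they are the minimum and the maximum of $\theta$ on the panel.
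\item For inner $i$, each of $L_i$ and $H_i$ is a union of $(i-1)$--panels and also a union of $(i+1)$--panels.
\item For every $c$, each of the sets $\{i : c\in L_i\}$ and $\{i : c\in H_i\}$ consists of one index or of two cyclically consecutive indices.
\item The set $S$ has $30$ elements and lies in one $1$--panel and in one $3$--panel. It is disjoint from $L_2,H_2,L_3,H_3$, and $\theta$ vanishes on it.
\end{enumerate}
\end{proposition}

We first choose the sets $L_i$ and $H_i$, then the vertices, and last the panels.

\subsection{Low and high chambers}

\begin{lemma}\label{Lem:Intervals}
One can assign to each $c\in C$ a set $I(c)$ of one index or two cyclically consecutive indices so that $L_i=\{c: i\in I(c)\}$ and $H_i=\iota(L_i)$ satisfy the following.
\begin{enumerate}[(a)]
\item $|L_i|=N/a_i$ and $|L_i\cap L_{i+1}|=r_i$ for all $i$.
\item $L_1$ consists of the minima of $\theta$ on the points, and $L_k$ of its minima on the lines. The set $L_2$ is a point and $L_{k-1}$ is a line. The set $L_3$ meets every point once, and $L_{k-2}$ meets every line once.
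\item For inner indices $i\leq j\leq i+3$,
\[ |L_i\cap H_j|=\begin{cases} r_i & \text{if } j=i+1,\\ r_ir_{i+2} & \text{if } j=i+3,\\ 0&\text{otherwise.}\end{cases} \]
Every $c$ in one of these intersections has $I(c)=\{i\}$ and $I(\iota c)=\{j\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The sets $L_1$ and $L_k$ are dictated by (b). Their union is the union of the low paths and their intersection is the set of roots. Choose two left planes. Let $L_2$ be the point at the end of the low path in the first, and let $L_{k-1}$ be the line at the end of the low path in the second.

Let $L_3$ consist of $D_3$ in the left planes and $D_7$ in the right planes. Let $L_{k-2}$ consist of $D_4$ in the left planes and $D_8$ in the right planes. We make two corrections. One flag of $L_2$ lies in $D_4$; in $L_{k-2}$, replace it by the flag of $D_9$ on the same line. One flag of $L_{k-1}$ lies in $D_3$; in $L_3$, replace it by the flag of $D_9$ at the same point. Now (b) holds, and so do (a) and (c) as far as they concern these six indices.

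Call a flag \emph{vacant} if it has no index yet. Add the index $4$ to two flags that lie only in $L_3$ and have vacant twins. Add the index $k-3$ to two such flags of $L_{k-2}$. To get (a), it remains to distribute among the vacant flags
\begin{itemize}
\item two copies of $\{i,i+1\}$, for each $4\leq i\leq k-4$, and
\item $N/a_i-4$ copies of $\{i\}$, for each $4\leq i\leq k-3$.
\end{itemize}
By (\ref{Eq:Euler}), the number of these sets equals the number of vacant flags.

First place the remaining pairs of twins required by (c). They use at most $12$ copies of each singleton, and at least $2a-4$ are available. If one of the two indices is $2$, $3$, $k-2$ or $k-1$, use a flag that has only this index and has a vacant twin. There are at least $a-8$ such flags in each case. Otherwise use two vacant twins. Call the flags that are still vacant \emph{movable}, and distribute the remaining sets among them arbitrarily. Fewer than $5N/a$ flags are not movable.

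Call a pair $\{c,\iota c\}$ \emph{bad} if it is not one of the pairs required by (c), but $I(c)$ and $I(\iota c)$ contain inner indices that differ by at most $3$. A bad pair has a movable member, say $c$. At most $16$ indices lie within distance $3$ of $I(c)\cup I(\iota c)$, and each belongs to at most $N/a$ flags. Since $21N/a<N/2$, there is a pair of movable twins $\{d,\iota d\}$ having none of these indices. Exchange $I(c)$ and $I(d)$. Afterwards neither of the two pairs is bad, and the other pairs are unchanged. Repeating this removes all bad pairs.
\end{proof}

\subsection{Vertices}
For $3\leq i\leq k-3$ we will choose a function $\eps_i\from C\to\{+,-\}$. Its two level sets are the \emph{blocks at vertex $i$}. For $i=1,2,k-2,k-1$, the only block at vertex $i$ is $C$. The blocks will be the sets of chambers around the vertices of $Y$. We need two of them in the middle range because $L_{i-1}$ and $L_{i+2}$ must be disjoint. In the next lemma, a condition on an undefined sign is void.

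\begin{lemma}\label{Lem:Signs}
There are functions $\eps_i$ with $\eps_i\circ\iota=-\eps_i$ and the following properties, where all sets $L_j,H_j$ have inner indices.
\begin{enumerate}[(a)]
\item On $L_i$ we have $\eps_{i-2}=+$ and $\eps_{i+1}=-$.
\item Outside $L_{i-1}\cup L_{i+1}\cup H_{i-1}\cup H_{i+1}$ we have $\eps_{i-1}=\eps_i$.
\item $L_i$ is divided equally by the blocks at vertex $i-1$, and also by those at vertex $i$.
\item Each block at vertex $i$ contains exactly one element of $L_i\cap L_{i+1}$ and exactly one of $L_i\cap H_{i+1}$. The intersection of a block at vertex $i$ with a block at vertex $i+2$ contains exactly one element of $L_i\cap H_{i+3}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For each $c$ we define $\eps_j(c)$ for all $j\in\ZZ$, and then discard the signs that are not needed. Let $I$ and $J$ be the sets of inner indices in $I(c)$ and in $I(\iota c)$. They are not both empty, because the twin of a flag in a low path is not in a low path. Below, $s$ denotes a sign that we are free to choose.

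Suppose first that $c$ is in none of the sets $L_i\cap H_{i\pm1}$. Put
\begin{align*}
(\eps_{i-2},\dots,\eps_{i+1})&=(+,s,s,-) &&\text{if } I=\{i\},\\
(\eps_{i-2},\dots,\eps_{i+2})&=(+,+,s,-,-) &&\text{if } I=\{i,i+1\}.
\end{align*}
For $J$ use the negatives of these patterns, with an independent free sign. By Lemma~\ref{Lem:Intervals}(c), the two patterns overlap in at most one place. The last sign of the earlier pattern equals the first sign of the later one. So we may extend the sequence by making it constant between the patterns and beyond them.

If $c\in L_i\cap H_{i+1}$, put
\[ (\eps_{i-2},\dots,\eps_{i+2})=(+,-,s,-,+), \]
and extend constantly. Give its twin the opposite signs. In all cases (a) and (b) hold, and we choose the free signs of twins to be opposite.

The sets in (d) have the sizes given by Lemma~\ref{Lem:Intervals}, and the signs that (d) concerns are free on them. Choose these so that (d) holds.

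It remains to arrange (c), which is a condition only for $3\leq i\leq k-2$. The sets $L_i\cap L_{i+1}$ and $L_i\cap H_{i+1}$ have the same size. The sign $\eps_{i-1}$ is $+$ on the first and $-$ on the second. So their union is divided equally at both vertices $i-1$ and $i$. The same holds for the union of $L_i\cap L_{i-1}$ and $L_i\cap H_{i-1}$, where $\eps_i$ is $-$ on the first and $+$ on the second. On the rest of $L_i$, the signs $\eps_{i-1}$ and $\eps_i$ are equal to one free sign. By (d), the sets $L_i\cap H_{i\pm3}$ are already divided equally. An even number of elements of $L_i$ is left. Give the sign $+$ to half of them and $-$ to the others.
\end{proof}

Applying $\iota$ gives the same statements with $L$ and $H$ exchanged and the signs reversed. It also shows that every block at vertex $i$ has $N/r_i=a_ia_{i+1}$ elements.

\subsection{Panels}
For each side $i$ we partition $C$ into \emph{classes}, which will be unions of $i$--panels. The classes of side $1$ are the points, and those of side $k$ are the lines.

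Let $i$ be inner, and let $M$ stand for $L$ or $H$. The \emph{marked} classes of side $i$ are the sets
\begin{align*}
&M_{i-1}\cap B, &&\text{with $i-1$ inner and $B$ a block at vertex $i-1$},\\
&M_{i+1}\cap B, &&\text{with $i+1$ inner and $B$ a block at vertex $i$}.
\end{align*}
They are pairwise disjoint by Lemma~\ref{Lem:Intervals}, and each has $a_i$ elements by Lemma~\ref{Lem:Signs}(c). Divide the remaining chambers into \emph{unmarked} classes, according to the blocks at vertices $i-1$ and $i$ that contain them. By Lemma~\ref{Lem:Signs}(a), every class of side $i$ lies in one block at vertex $i-1$ and in one block at vertex $i$. For a class $E$ of side $i$, put $p(E)=|E|/a_i$.

\begin{lemma}\label{Lem:Product}
The numbers $p(E)$ are integers. If $E$ and $E'$ are classes of sides $i$ and $i+1$ that lie in the same block $B$ at vertex $i<k$, then
\begin{equation}\label{Eq:Product}
|E\cap E'|=p(E)\,p(E').
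\end{equation}
\end{lemma}

\begin{proof}
Suppose that both classes are marked. Then $E$ comes from $M_{i-1}$ or $M_{i+1}$, and $E'$ comes from $M'_i$ or $M'_{i+2}$, where $M'$ also stands for $L$ or $H$. If the two indices are consecutive, then $|E\cap E'|=1$ by Lemma~\ref{Lem:Signs}(d). Otherwise they are $i-1$ and $i+2$, so $3\leq i\leq k-3$. Since both classes lie in $B$, Lemma~\ref{Lem:Signs}(a) gives $M\neq M'$. Again $|E\cap E'|=1$ by Lemma~\ref{Lem:Signs}(d).

If $3\leq i\leq k-3$, then by Lemma~\ref{Lem:Signs}(b) the block $B$ contains just one unmarked class of each of the two sides. Since $|B|=a_ia_{i+1}$, the value of $p$ on these classes is an integer, and the remaining cases of (\ref{Eq:Product}) follow by subtraction.

Let $i=2$. The classes of side $2$ are $L_3$, $H_3$ and one unmarked class, for which $p=a-2$. Let $E'$ be an unmarked class of side $3$. It lies in a block $B'$ at vertex $3$, and $M_3\cap B'$ is a marked class of side $4$. So $|M_3\cap E'|=p(E')$ by the case $i=3$. The rest follows by subtraction.

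Let $i=1$. Each point meets $L_3$ once, $H_3$ once, and the unmarked class in $a-2$ flags, as required. The cases $i=k-2,k-1$ are symmetric.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop:Complex}]
We split the classes one at a time, keeping the conclusion of Lemma~\ref{Lem:Product} true. Let $E$ be a class of an inner side $i$. Each class $E'$ of side $i+1$ in the same block meets $E$ in $p(E)p(E')$ chambers. Divide this intersection into $p(E')$ groups of size $p(E)$. Do the same for the classes of side $i-1$.

The two families of groups are the vertices of a $p(E)$--regular bipartite multigraph whose edge set is $E$. By K\"onig's theorem, $E$ is a disjoint union of $p(E)$ perfect matchings. Each has $a_i$ elements, and meets each of the above classes $E'$, of either neighbouring side, in $p(E')$ chambers. Replace $E$ by these matchings. Equation (\ref{Eq:Product}) still holds.

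In the end $p=1$ on every class, and we declare the classes to be the panels. By (\ref{Eq:Product}), the panels in each block form a complete bipartite graph. All chambers share the vertex of type $1$, so the complex $Y$ is connected. It is therefore a $\Pi$--complex.

Properties (2) and (3) hold by construction. For inner $i$, each of $L_i$ and $H_i$ meets each block at vertex $i$ in a single $(i+1)$--panel. This gives (1).

To get (4), we split side $3$ first. Let $E$ and $E'$ be the unmarked classes of sides $3$ and $4$ in the block $\eps_3=+$, and let $U=E\cap E'$. This block contains three marked classes of side $3$ and four of side $4$. So $|U|=(b-3)(a-4)$, and each panel cut from $E$ contains $a-4$ elements of $U$. There are $2b$ points, so some point contains more than $48$ elements of $U$. At most four of them have $\theta\neq0$. Let $S$ consist of $30$ of the others. All elements of $U$ lie in the same class of side $2$ and in the same class of side $4$. We may therefore permute them among the panels cut from $E$, so that $S$ lies in a single panel.
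\end{proof}

\section{Mapping tori}\label{Sec:Tori}

Choose positive integers $d_i$ for the inner indices, with $d_2=1$. For inner $i$, let $u_i\from C\to\ZZ$ be $-1$ on $L_i$, $d_i$ on $H_i$, and $0$ elsewhere. Put $u_1=u_k=0$.

Define a complex $X$ with chamber set $C\times\ZZ$. Its $i$--panels are the sets
\[ \{(c,t+u_i(c)) : c\in P\}, \]
where $P$ is an $i$--panel of $Y$ and $t\in\ZZ$. By Proposition~\ref{Prop:Complex}(2), the function $u_i$ is constant on $(i\pm1)$--panels. Hence the chambers around a vertex of type $i$ in $X$ are the pairs $(c,t+u_i(c)+u_{i+1}(c))$, where $t$ is fixed and $c$ runs over the chambers around a vertex of $Y$. Thus $X\to Y$ is a covering, and $\ZZ$ acts on $X$ by translating the second coordinate.

Let $v_t$ be the vertex of type $1$ that lies in the chambers $(c,t+u_2(c))$. We call $t$ its \emph{level}. Since $u_2$ takes values in $\{-1,0,1\}$, we have:
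\begin{equation}\label{Eq:Levels}
\text{if $v_s$ and $v_t$ are adjacent to a common vertex of type $k$, then } |s-t|\leq2.
\end{equation}
Moreover, $v_t$ and $v_{t+1}$ are always adjacent to a common vertex of type $k$, namely a lift of the plane that contains the point $L_2$. In particular, $X$ is connected.

\begin{lemma}
The function $h(c,t)=t+\theta(c)$ is a height function on $X$.
\end{lemma}

\begin{proof}
Since $|\theta|\leq1/3$, the chamber $(c,t)$ is the unique lowest one along its side $i$ exactly when $c\in L_i$.

Consider a vertex of type $i$. If $i$ and $i+1$ are inner, then $u_i+u_{i+1}$ has a unique minimum there, at the chamber in $L_i\cap L_{i+1}$. If $i=1$, the lowest chamber is the minimum of $\theta$ on the point $L_2$, which is the chamber in $L_1\cap L_2$. The case $i=k-1$ is symmetric. If $i=k$, the lowest chamber is the root, which is the only chamber of that plane in $L_k\cap L_1$.

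So a chamber is lowest at a vertex exactly when it is lowest along both adjacent sides. The same argument applies to highest chambers. The lemma now follows from Proposition~\ref{Prop:Complex}(3).
\end{proof}

Half-integers are not values of $h$. Put $G=G_{-1/2}$. By Proposition~\ref{Prop:Morse}, this finite graph is connected.

\begin{lemma}\label{Lem:Rank}
For every $n\geq10^{11}$, the $d_i$ can be chosen so that $G$ has rank $n$.
\end{lemma}

\begin{proof}
Put $\ell_i=1+d_i$ for inner $i$, and $\ell_1=\ell_k=0$. An edge of $Y$ of type $i$ has $\ell_i$ lifts in $G$, and a vertex of type $i$ has $\ell_i+\ell_{i+1}$. Therefore
\[ \operatorname{rank}(G)-1=\sum_{i=2}^{k-1}(1+d_i)\Bigl(\frac N{a_i}-r_{i-1}-r_i\Bigr). \]
When all $d_i$ equal $1$, the sum is $400b+39204<4.2\cdot10^{10}$. The coefficients of $d_3$ and $d_4$ are $2b-3$ and $200$, which are coprime. Increasing $d_3$ and $d_4$ therefore adds any prescribed integer that is at least $199(2b-4)$, and this number is less than $4.2\cdot10^{10}$.
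\end{proof}

Fix such a choice and identify $\pi_1G$ with $F_n$. We now reglue $X$. For each $t$, the chambers $(c,t)$ with $c\in S$ share their side $1$ and their side $3$, by Proposition~\ref{Prop:Complex}(4). So their sides of type $2$ are $30$ distinct edges with the same two endpoints, one of which is $v_t$.

\begin{definition}
Let $\bsig=(\sigma_t)_{t\in\ZZ}$ be a sequence of permutations of $S$. The complex $X(\bsig)$ is obtained from $X$ as follows. For every $t$ and every $c\in S$, detach side $2$ of $(c,t)$ and attach it to the edge that was side $2$ of $(\sigma_t(c),t)$.
\end{definition}

The $1$--skeleton does not change. Neither do the links, as graphs, because the reglued corners are only permuted. So $X(\bsig)$ is a $\Pi$--complex. The chambers reglued by $\sigma_t$ all have height $t$, and they are neither lowest nor highest along side $2$. Hence $h$ is a height function on $X(\bsig)$, with the same graphs $G_s$.

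\begin{proposition}\label{Prop:Torus}
There are elements $\psi_\sigma\in\out$, for $\sigma\in\Sym(S)$, with the following property. If $\bsig$ has period $p$, then $X(\bsig)/p\ZZ$ is a compact $\Pi$--complex whose fundamental group is the mapping torus of $\psi_{\sigma_0}\cdots\psi_{\sigma_{p-1}}$.
\end{proposition}

\begin{proof}
Translation identifies every graph $G_{t-1/2}$ with $G$. The part of $X(\bsig)$ between $G_{t-1/2}$ and $G_{t+1/2}$ depends, up to translation, only on $\sigma_t$. By Proposition~\ref{Prop:Morse} it defines a homotopy equivalence $G_{t+1/2}\to G_{t-1/2}$. Let $\psi_{\sigma_t}$ be the induced element of $\out$.

The inclusion $G\to X(\bsig)$ is a homotopy equivalence, and translation by $p$ acts on $\pi_1X(\bsig)=F_n$ as the stated product. The action of $p\ZZ$ is free and cocompact, and the proposition follows.
\end{proof}

\section{Irreducibility}\label{Sec:Irreducible}

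Write $v(\Lambda)$ and $e(\Lambda)$ for the numbers of vertices and edges of a graph $\Lambda$. Let $\Lambda_i$ be the link of a vertex of type $i$, and put
\[ \gamma_i=\frac{v(\Lambda_i)-2}{e(\Lambda_i)}=\frac1{a_i}+\frac1{a_{i+1}}-\frac{2r_i}N. \]
Equation (\ref{Eq:Euler}) says that $\sum_i\gamma_i=2$.

\begin{lemma}\label{Lem:Link}
Let $\Lambda\subset\Lambda_i$ be a subgraph with at least two vertices and no vertex of valence one. Then $\gamma_i\,e(\Lambda)\leq v(\Lambda)-2$. Equality holds only if $\Lambda=\Lambda_i$ or $\Lambda$ consists of two isolated vertices.
\end{lemma}

\begin{proof}
This is clear if $\Lambda$ has no edges. Otherwise we may delete its isolated vertices. We may also assume that $\Lambda$ omits a vertex of $\Lambda_i$, since the remaining case is clear. We must prove strict inequality.

Let $i<k$, and suppose that $\Lambda$ has $x\geq2$ and $y\geq2$ vertices in the two parts. Then
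\[ \frac{v(\Lambda)-2}{e(\Lambda)}\geq\frac{x+y-2}{xy}=\frac12-2\Bigl(\frac12-\frac1x\Bigr)\Bigl(\frac12-\frac1y\Bigr). \]
Both parts of $\Lambda_i$ have at least three vertices, so the right side is greater than $\gamma_i$.

Let $i=k$. Put $V=v(\Lambda_k)=2\nu$ and $x=v(\Lambda)$, so that $6\leq x<V$. The graph $\Lambda_k$ is $a$--regular, with second largest eigenvalue $\sqrt q$. By the usual spectral bound \cite{AM}, the number of edges leaving the vertex set of $\Lambda$ is at least
\[ (a-\sqrt q)\,\frac{x(V-x)}V\geq\frac{3a(V-x)}V>\frac{2a(V-x)}{V-2}. \]
Hence
\[ 2e(\Lambda)<ax-\frac{2a(V-x)}{V-2}=\frac{aV(x-2)}{V-2}=\frac{2(x-2)}{\gamma_k}. \qedhere \]
\end{proof}

\begin{proposition}\label{Prop:Irreducible}
If $\Gamma_\phi$ is the fundamental group of a compact $\Pi$--complex $Z$, then $\phi$ is atoroidal and fully irreducible.
\end{proposition}

\begin{proof}
By Theorem~\ref{Thm:Local}, $\Gamma_\phi$ is hyperbolic. So it does not contain $\ZZ^2$, and $\phi$ is atoroidal.

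Suppose that a positive power of $\phi$ fixes the conjugacy class of a nontrivial proper free factor $A$. Then $\Gamma_\phi$ has a subgroup $K=A\rtimes\ZZ$ with $K\cap F_n=A$. This subgroup has infinite index and is not cyclic. It is the fundamental group of the mapping torus of a graph map, so it is finitely presented and $1-b_1(K)+b_2(K)=0$.

Represent generators of $K$ by a map from a finite graph to $Z$, and attach van Kampen diagrams along the relators. This gives a combinatorial map from a finite $2$--complex to $Z$ that induces an isomorphism onto $K$. Fold its $1$--skeleton to an immersion \cite{Sta}, and then identify $2$--cells that have the same boundary and the same image. These operations are surjective on fundamental groups. So we obtain a finite complex $Z'$ with $\pi_1Z'=K$ and a map $Z'\to Z$ that is injective on links. Collapse free faces and vertices of valence one, for as long as there are any. Since $b_2(Z')\geq b_2(K)$, we have $\chi(Z')\geq0$.

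For a vertex $x$ of $Z'$, let $\Lambda_x$ be its link and $i(x)$ its type. Every $2$--cell has one corner of each type, and $\sum\gamma_i=2$. Therefore
\[ 2\chi(Z')=\sum_x\bigl(2-v(\Lambda_x)+\gamma_{i(x)}\,e(\Lambda_x)\bigr). \]
By Lemma~\ref{Lem:Link} no term is positive, so all terms vanish. Thus each link either is a full link of $Z$ or consists of two isolated vertices. A neighbour of a vertex of the first kind is again of the first kind. So $Z'$ is a finite cover of $Z$ or a circle. Then $K$ has finite index or is cyclic, a contradiction.
\end{proof}

\section{Quasi-isometry classes}\label{Sec:QI}

A \emph{projective structure} on a set with $q+1$ elements is a bijection with $\PP^1(\FF_q)$, taken up to $\mathrm{PGL}_2(\FF_q)$. Since $q$ is prime, every collineation of $\PP^2(\FF_q)$ is projective. So the lines through a point, and the points on a line, carry projective structures that are respected by all automorphisms of the incidence graph.

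Let $v$ be a vertex of type $1$ in a $\Pi$--complex, and let $E_v$ be the set of the $q+1$ edges of type $2$ at $v$. Let $e$ be one of the $2b$ edges of type $1$ at $v$. The chambers containing $e$ are in bijection with $E_v$. They are also the lines through the point $e$ in the link of the other endpoint of $e$. Thus $e$ defines a projective structure on $E_v$.

\begin{definition}
The \emph{color} of $v$ is the multiset of these $2b$ projective structures, up to bijections of $E_v$. The color of a vertex of type $k-1$ is defined in the same way, using the edges of types $k$ and $k-1$.
\end{definition}

Colors are preserved by coverings. In $X(\bsig)$, the color of $v_t$ depends only on $\sigma_t$, and all vertices of type $k-1$ have the same color.

\begin{lemma}\label{Lem:Colors}
As $\sigma_t$ runs over $\Sym(S)$, the color of $v_t$ takes at least ten values.
\end{lemma}

\begin{proof}
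Regluing by $\sigma$ changes only the structure defined by the edge of type $1$ that is common to the reglued chambers. It changes this structure by a permutation of $30$ elements of $E_{v_t}$. So the multiset has the form $\mu+\{s_\sigma\}$, where $\mu$ does not depend on $\sigma$. The stabilizer of a projective structure has order less than $q^3$, so the map $\sigma\mapsto s_\sigma$ is at most $q^3$--to--one.

Fix $\sigma$ and a member $s$ of $\mu$. A bijection that carries $\mu+\{s_\sigma\}$ to some $\mu+\{s_{\sigma'}\}$ takes one of $2b$ given structures to $s$. There are at most $2bq^3$ such bijections, and each determines $s_{\sigma'}$. Hence at most $2bq^6<10^{21}$ permutations give any one color, whereas $30!>10^{32}$.
\end{proof}

Choose permutations $\sigma(j,\delta)$, for $0\leq j\leq4$ and $\delta\in\{0,1\}$, that give ten different colors. For $\omega\in\{0,1\}^\ZZ$ define $\bsig$ by $\sigma_{5l+j}=\sigma(j,\omega_l)$, and let $\Delta_\omega$ be the universal cover of $X(\bsig)$. A vertex of type $1$ in $\Delta_\omega$ inherits a level $5l+j$. Its color determines $j$ and $\omega_l$.

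\begin{proposition}\label{Prop:Shift}
If $\Delta_\omega$ and $\Delta_{\omega'}$ are isomorphic $2$--complexes, then $\omega'$ is a shift of $\omega$.
\end{proposition}

\begin{proof}
Let $g$ be an isomorphism. The vertices of type $k$ are the only ones whose links have girth $6$. So on each chamber, $g$ either preserves types or takes side $i$ to side $k+1-i$. Which of these happens is determined by the restriction of $g$ to any one side. Any two chambers are joined by a sequence of chambers in which consecutive ones share a side. So the same alternative holds on all chambers.

In the second case, $g$ takes vertices of type $1$ to vertices of type $k-1$ with the same colors. This is impossible, since the former have at least five colors and the latter have one. So $g$ preserves types and colors.

By lifting a path from $X(\bsig)$, choose vertices $\tilde v_t\in\Delta_\omega$ of type $1$ and level $t$, for all $t\in\ZZ$, so that $\tilde v_t$ and $\tilde v_{t+1}$ are adjacent to a common vertex of type $k$. Let $f(t)$ be the level of $g(\tilde v_t)$. Comparing colors gives $f(t)\equiv t\pmod5$, and (\ref{Eq:Levels}) gives $|f(t+1)-f(t)|\leq2$. Hence $f(t)=t+5l_0$ for a constant $l_0$. Comparing colors again gives $\omega'_{l+l_0}=\omega_l$ for all $l$.
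\end{proof}

\begin{theoremB}
For every $n\geq10^{11}$ there are $\phi_0,\phi_1\in\out$ so that every $\phi_w$ is atoroidal and fully irreducible, and so that conditions \textup{(1)--(4)} of the introduction are equivalent.
\end{theoremB}

\begin{proof}
Choose the $d_i$ by Lemma~\ref{Lem:Rank}, and put
\[ \phi_\delta=\psi_{\sigma(0,\delta)}\,\psi_{\sigma(1,\delta)}\cdots\psi_{\sigma(4,\delta)},\qquad \delta=0,1. \]
By Proposition~\ref{Prop:Torus}, $\Gamma_{\phi_w}$ is the fundamental group of a compact $\Pi$--complex with universal cover $\Delta_{w^\infty}$. By Proposition~\ref{Prop:Irreducible}, $\phi_w$ is atoroidal and fully irreducible.

If $\Gamma_{\phi_w}$ and $\Gamma_{\phi_z}$ are quasi-isometric, then so are $\Delta_{w^\infty}$ and $\Delta_{z^\infty}$. By Theorems~\ref{Thm:Local} and~\ref{Thm:Xie} these complexes are isomorphic. So (1) implies (4), by Proposition~\ref{Prop:Shift}.

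If (4) holds, then $w^{|z|}$ is a cyclic permutation of $z^{|w|}$, which gives (3). The mapping torus of a positive power of $\phi$ has finite index in $\Gamma_\phi$. So (3) implies (2), and (2) implies (1).
\end{proof}

\begin{theoremA}
For every $n\geq10^{11}$ there is $\kappa>0$ so that, for all large $R$, the mapping tori of the atoroidal fully irreducible elements of $\out$ with dilatation at most $R$ meet at least $R^\kappa$ quasi-isometry classes.
\end{theoremA}

\begin{proof}
Let $A>1$ be a common Lipschitz constant for representatives of $\phi_0$ and $\phi_1$ on a rose. Then $\lambda_{\phi_w}\leq A^{|w|}$. For $\ell\geq4$, the shift on $\{0,1\}^\ZZ$ has at least $2^{\ell-1}/\ell$ orbits of least period $\ell$. By Theorem~B they give distinct quasi-isometry classes. Take $\ell=\lfloor\log R/\log A\rfloor$ and any $\kappa<\log2/\log A$.
\end{proof}

\section{Questions}

Our argument depends on the rigidity of buildings, so it does not decide whether two arbitrary mapping tori are quasi-isometric. It suggests the following questions.

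\begin{question}
Does Theorem~A hold for every $n\geq3$?
\end{question}

\begin{question}
If $\phi$ and $\psi$ are atoroidal and fully irreducible, and $\Gamma_\phi$ is quasi-isometric to $\Gamma_\psi$, must the two groups be commensurable?
\end{question}

\begin{question}
Is there a number ${\sf P}$ so that the atoroidal fully irreducible automorphisms that are ${\sf P}$--small in the sense of \cite{AR}, taken over all ranks, have mapping tori in infinitely many quasi-isometry classes?
\end{question}

\end{document}
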